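# Constant Work per Update for Parallel Batch-Dynamic Maximal Independent Set

Claude

*Autonomous unpublished manuscript*

## Abstract

We show how to maintain a maximal independent set (MIS) of an $n$-vertex graph under batches of edge insertions and deletions, against an oblivious adversary. The algorithm does constant expected amortized work per updated edge, which is optimal, and has $O(\log^3 n)$ depth per batch with high probability. The best previous batch-dynamic algorithm, due to Blelloch, Brady, Dhulipala, Fineman and Lo (2026), does $O(\log^3 n)$ expected work per updated edge.

Earlier algorithms with polylogarithmic cost maintain the greedy MIS for one fixed random order. Ours instead sends a displaced vertex to the back of the order with a fresh coin. An update then never starts a chain of evictions within a level, so one static parallel MIS computation repairs each level. The analysis extends the sample-space pricing that Blelloch and Brady (2025) used for maximal matching.

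## 1 Introduction

This paper is about keeping an MIS up to date while edges are inserted and deleted in batches, with each batch processed in parallel.

In the sequential setting, Censor-Hillel, Haramaty and Karnin showed that the greedy MIS for a random vertex order changes in $O(1)$ vertices per update in expectation [CHK16]. Finding those vertices quickly proved harder. Assadi, Onak, Schieber and Solomon gave the first sublinear update times [AOSS18, AOSS19]. Behnezhad et al. [BDHSS19] and Chechik and Zhang [CZ19] then reached $O(\log^4 n)$ expected time.

The polylogarithmic bounds assume an oblivious adversary, who fixes the updates without seeing the algorithm's random choices. Against an adaptive adversary the known bounds are polynomial, and there is a conditional polynomial lower bound for combinatorial algorithms; see [CFZ26]. We assume an oblivious adversary throughout.

A parallel batch-dynamic algorithm is measured by its total work and by its depth on each batch. Of the three standard symmetry-breaking problems, two can already be solved with constant work per update and polylogarithmic depth. Blelloch and Brady (BB) achieved this for maximal matching [BB25], improving on Ghaffari and Trygub [GT24]. Ghaffari and Koo achieved it for $(\Delta+1)$-coloring; see [DDGW26, Appendix C.3]. For the third problem, MIS, the best algorithm does $O(b\log^3 n)$ expected work on a batch of $b$ updates [BBDFL26]. We show that constant work is possible for MIS as well.

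**Theorem 1.1.** *There is a randomized parallel algorithm that explicitly maintains an MIS of an initially edgeless $n$-vertex graph under batches of edge insertions and deletions chosen by an oblivious adversary. If the batches contain $N$ updates in total, the expected work is $O(n+N)$. Each batch has depth $O(\log^3 n)$ with high probability. The batches may have any sizes.*

The $O(n)$ term is for initialization. Reading the updates takes $\Omega(N)$ work, so the bound is optimal. An arbitrary starting graph can be supplied as the first batch.

We give up two properties of [BBDFL26]. Our work bound is amortized, like that of BB, whereas theirs holds in expectation for each batch. Our MIS also depends on the history of updates, so it does not inherit the guarantees of the random greedy MIS for correlation clustering.

### 1.1 Relationship to Prior Algorithms

Our starting point is the way BB hide a solution from the adversary. They repair a matching by running a static random greedy algorithm, and assign each match a price equal to the size of its sample space. The sample space is itself random. Nevertheless, given the history of the greedy run, the match is uniform within it, so each deletion pays $O(1)$ in expectation [BB25, Section 3.1]. Lemmas 3.3 and 5.1 are our versions of this statement. We also follow BB in settling lazily with a static algorithm and in bounding induced changes in aggregate. Laziness goes back to Solomon [Sol16], and the distinction between natural and induced changes to Baswana, Gupta and Sen [BGS11].

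From work on MIS we take three ideas. Processing a random sample sparsifies the remaining graph [BFS12, ACGMW15]. Samples of increasing rate can be maintained dynamically [AOSS19, CZ19]. Edges can be stored according to when their endpoints are eliminated [BDHSS19].

The argument of BB does not transfer directly. In their algorithm an edge lies in one sample space at a time. A vertex lies in many neighborhoods at once, and it stays in them if it is not chosen. An oblivious sequence of updates might therefore remove the sampled vertices while leaving the others in place. We prevent this with a cancellation rule under which the lifetime of a random choice depends only on *older* random choices. This resembles the analysis of epoch durations in [BGS11], but it applies to many overlapping neighborhoods simultaneously.

A second difficulty is that an edge can be present in $\Theta(\log n)$ levels, so we cannot charge it even a constant per level. We use actual degrees to pay for changes close to an update. For all other changes we use a fixed price per level and show that the total decreases geometrically.

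## 2 Preliminaries

**Dynamic model.** The vertex set $V$ is fixed, with $|V|=n\ge2$. The graph $G^0$ has no edges, and $G^t$ is the graph at *time $t$*, after the $t$-th batch. A batch is nonempty and updates each pair of vertices at most once. We fix a finite sequence of batches throughout.

**Parallel model.** We use the fork-join model with concurrent writes, as in [BB25, Section 2]. A word holds a vertex name or a batch number, and a coin of precomputed bias can be flipped in constant expected time. "With high probability" (whp) means with probability at least $1-n^{-c}$ for any chosen constant $c$.

**Standard algorithms.** We use filtering, semisorting, random permutations, and resizable dictionaries with batch operations [GMV91, GSSB15]. On $k\le n^{O(1)}$ items, each takes $O(k)$ expected amortized work and $O(\log n)$ depth whp. Their internal randomness does not affect which MIS we compute.

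The *greedy MIS* for a vertex order scans the vertices and takes each one that has no neighbor already taken.

**Lemma 2.1** ([BFS12, FN20]). *For a graph with $n'\le n$ vertices and $m'$ edges, the greedy MIS for a uniformly random order can be computed in $O(n'+m')$ expected work and $O(\log^2 n)$ depth whp.*

*Proof.* Each vertex counts its undecided earlier neighbors. In a round, undecided vertices with count zero are taken, their undecided neighbors are rejected, and the counts are updated by semisorting. Each edge is handled $O(1)$ times. Fischer and Noever [FN20] prove that there are $O(\log n)$ rounds whp. ∎

## 3 Random Greedy Selection under Updates

We first describe a single *level*. It has a rate $p=1/s$, where $s$ is a positive integer. Its input is a sequence of induced subgraphs $H^t=G^t[U^t]$ that does not depend on the level's own random choices.

The level issues *tickets* to vertices. A ticket has a coin, flipped when the ticket is issued, that is heads with probability $p$. Tickets are ordered by age, and a vertex holds at most one. A vertex holding a heads ticket is a *pick*.

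At time $0$ every vertex of $U^0$ receives a ticket, in order of name. Batch $t$ is processed in two steps.

1. **Cancel.** The ticket that $v$ held at time $t-1$ is cancelled if $v\notin U^t$. It is also cancelled if $H^t$ has an edge $uv$ such that $u$ held an *older* heads ticket at time $t-1$.
2. **Settle.** The *candidates* are the vertices of $H^t$ that now have no ticket and no pick neighbor. Scan them in a fresh uniformly random order. Issue a ticket to each one that still has no pick neighbor when it is reached.

The *survivors* are the vertices of $H^t$ that are not picks and have no pick neighbor.

**Lemma 3.1.** *At all times the picks are independent, every vertex without a ticket has a pick neighbor, and every survivor holds a tails ticket. If $v\in U^t$ and its ticket is cancelled in batch $t$, then the batch inserts an edge between $v$ and a pick of time $t-1$.*

*Proof.* Both steps ensure that no ticket holder has a neighbor holding an older heads ticket. Hence the picks are independent. The next two claims follow from the settle step. For the last, the edge $uv$ that causes the cancellation cannot have been in $H^{t-1}$. Both endpoints were in $U^{t-1}$, so the edge is new. ∎

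### 3.1 Random Selection with Cancellations

The cancel step treats heads and tails tickets alike. A tails ticket is cancelled by an older pick, and is never cancelled by a newer one. This gives the property on which the analysis rests.

**Lemma 3.2.** *Fix the input and, for each batch, a permutation of $V$ that orders the candidates. Number the tickets in order of issue. The holder of ticket $k$, and the set of times at which it is held, are determined by the coins of tickets $1,\dots,k-1$.*

*Proof.* Use induction on $k$. Only the first $k-1$ coins have been used when ticket $k$ is issued, so they determine its holder $v$ and its batch. The ticket is cancelled in the first later batch $t$ in which either $v\notin U^t$, or a neighbor of $v$ in $H^t$ held a heads ticket numbered below $k$ at time $t-1$. The first condition depends only on the input. By induction, the second is determined by the first $k-1$ coins. ∎

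For $S\subseteq V$, let $Y^t(S)$ be the number of tickets held in $S$ at time $t$ if all of them are tails, and $0$ otherwise. Those tickets play the role of a sample space. They form a random set, but we learn whether a ticket belongs to it before we see its coin.

**Lemma 3.3.** *Fix a set $S$, a time $t$, distinct vertices $x_1,\dots,x_a$ with $a\ge0$, and times $t_1,\dots,t_a$. Let $\mathcal E$ be the event that each $x_i$ is a pick at time $t_i$. Then, for every integer $K\ge0$:*

1. $\Pr[\mathcal E]\le p^a$.
2. $\mathbb E\big[\mathbf 1_{\mathcal E}\,(Y^t(S)-Ks)^+\big]\le p^a s\,e^{-K}$.
3. $p\,\mathbb E[Y^t(S)]\le\Pr[S\text{ contains a pick at time }t]$.

*Proof.* If $p=1$ then $Y^t(S)=0$ and there is nothing to prove. Otherwise, fix the permutations and reveal the coins in order of issue. Call a ticket *required* if some $x_i$ holds it at time $t_i$, and *marked* if a vertex of $S$ holds it at time $t$. By Lemma 3.2, both properties are known before its coin is revealed.

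Fix $k\ge0$ and form a product with one factor per ticket. A required ticket contributes $\mathbf 1[\text{heads}]/p$. Each of the first $k$ marked tickets that are not required contributes $\mathbf 1[\text{tails}]/(1-p)$. All other tickets contribute $1$. Every factor has conditional mean $1$, so the product has mean $1$.

If $\mathcal E$ holds and $Y^t(S)\ge k$, the product equals $p^{-a}(1-p)^{-k}$. Indeed, when $k\ge1$ all marked tickets are tails, so none is required. Therefore
$$\Pr[\mathcal E\text{ and }Y^t(S)\ge k]\le p^a(1-p)^k .$$
Taking $k=0$ gives (1), and summing over $k>Ks$ gives (2).

For (3), let $Z$ count the marked tickets up to and including the first marked heads, or all marked tickets if there is no such heads. Each counted ticket is heads with conditional probability $p$. So $p\,\mathbb E[Z]$ is the probability that some marked ticket is heads. Finally, $Y^t(S)\le Z$. ∎

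## 4 Algorithm

Set $R=10^4$ and $L=\lceil\log_R n\rceil$. We run levels $j=0,\dots,L$ with independent randomness and rates $p_j=R^{j-L}$. Level $j$ has input $H_j^t=G^t[V_j^t]$, where $V_0^t=V$ and $V_{j+1}^t$ is the set of survivors of level $j$. The input of a level depends only on earlier levels, as Section 3 requires.

The output is the set of picks of all levels. It is independent, because the picks of one level are independent and no survivor is adjacent to them. It is maximal, because $p_L=1$ and so level $L$ has no survivors.

| Symbol | Meaning |
|---|---|
| $s_j=1/p_j$ | scale of level $j$; note that $s_0\ge n$ |
| $h_j=L-j+1$ | number of levels from $j$ on; $h_j\le s_j$ and $\sum_j p_jh_j=O(1)$ |
| $\lambda^t(v)$ | the last level $j$ with $v\in V_j^t$ |
| $\Gamma_j^t(v)$ | neighbors of $v$ in $H_j^t$; empty if $v\notin V_j^t$ |
| $d_j^t(v)$ | $\lvert\Gamma_j^t(v)\rvert$, which is nonincreasing in $j$ |

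**Data structures.** We do not store the graphs $H_j$ separately. Each vertex stores its level $\lambda(v)$ and a flag saying whether it is a pick of that level. During a batch a vertex may temporarily have $\lambda(v)=\infty$; we then call it *open*.

An edge $uv$ has *label* $\min(\lambda(u),\lambda(v))$. Each endpoint keeps its edges in one dictionary per label. A counter $c(v,j)$ gives the number of label-$j$ edges from $v$ to picks of level $j$. For $j\le\lambda(v)$ we also store the timestamp of the level-$j$ ticket of $v$, or the fact that it has none. A timestamp consists of a batch number and a position in that batch's order.

To *move* a set of vertices is to change their levels or flags and update the affected labels and counters. Moving $v$ between levels $i$ and $i'$ touches only its edges with label at least $\min(i,i')$. If $v$ moves to an earlier level $i'$ without becoming a pick, only labels greater than $i'$ are touched. Whenever a pick of level $i$ loses its flag, its neighbors across label-$i$ edges are added to a list `queue(i)`.

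```
update(batch):
  insert and delete the edges; adjust the counters
  parfor each updated edge, in both orientations (u,v):
    if u is a pick and λ(v) ≥ λ(u):
      add v to queue(λ(u)), and record the edge with it
  open ← ∅
  for j from the first nonempty queue to L:             // round j
    apply the cancel step to the recorded inserted edges of level j
      whose endpoints both have λ ≥ j; cancelled picks lose their flags
    active ← open ∪ {v in queue(j) : λ(v) ≥ j};  empty queue(j)
    cand ← {v in active : v has no level-j ticket and c(v,j) = 0}
    order cand at random, and flip a coin of bias p_j for each member
    P ← greedy MIS of the candidates whose coin is heads
    issue its ticket to each candidate with no earlier neighbor in P
    move P to level j, as picks
    move to level j each v that is active or adjacent to P
      and has λ(v) > j and c(v,j) > 0
    move to level ∞ each active non-pick v with λ(v) = j and c(v,j) = 0
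    open ← {v in active : λ(v) = ∞}
```
**Figure 1.** Processing a batch. A vertex that is open at the start of round $j$ has no level-$j$ ticket.

**Lemma 4.1.** *Figure 1 carries out the process of Section 3 at every level.*

*Proof.* We show by induction that the following hold at the start of round $j$.

- The earlier levels are in their time-$t$ state.
- The set $\{v:\lambda(v)\ge j\}$ equals $V_j^t$.
- The open vertices are exactly $V_j^t\setminus V_j^{t-1}$.
- The other vertices of $V_j^t$ still have their old levels, flags, and tickets at levels $j$ and later.

By Lemma 3.1, the round performs all remaining cancellations. Consider a vertex of $V_j^t$ that is not active. It belongs to $V_j^{t-1}$, keeps any ticket it had, loses no pick neighbor, and gains no edge to an old pick. It is therefore not a candidate, and its status changes only if it is adjacent to $P$.

The set $P$ and the issued tickets are exactly those produced by the sequential settle step. Coins of candidates that receive no ticket are discarded. The three moves then restore the four properties for $j+1$. Before the first nonempty queue, no ticket or survivor set changes. ∎

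**Initialization.** At time $0$, the level $\lambda(v)$ is the first level at which the coin of $v$ is heads. We store only this value and treat a missing timestamp as that of an initial ticket. Since $\Pr[\lambda(v)\le j]\le2p_j$, we can draw $\lambda(v)$ in $O(1)$ expected steps by scanning downward from $L$ with precomputed conditional probabilities. Initialization takes $O(n)$ expected work.

## 5 Analysis

Set $K=25$. Let $\mathcal F_j$ denote all random choices ever made by levels $0,\dots,j-1$. Given $\mathcal F_j$, the entire input of level $j$ is fixed. We may therefore apply Lemma 3.3 at level $j$ to any sets and vertices determined by $\mathcal F_j$.

If $w$ survives level $j$, then $\Gamma_j^t(w)$ contains no pick and every surviving neighbor holds a ticket. Thus
$$d_{j+1}^t(w)\le Y^t(\Gamma_j^t(w)),\tag{1}$$
where $Y$ refers to level $j$. Define the *load* of $w$ after level $j$ by
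$$\Lambda_j^t(w)=\sum_{i>j}p_i\,d_i^t(w).$$
The next lemma is the pricing statement. A vertex pays its degree with probability $p_i$ at each level $i$, and its expected payment over *all* levels is constant.

**Lemma 5.1.** *For all $w,t,j$ we have $\mathbb E[\Lambda_j^t(w)\mid\mathcal F_j]\le R$. If $\mathcal E$ is the event that $a$ specified distinct vertices are level-$j$ picks at specified times, then*
$$\mathbb E[\mathbf 1_{\mathcal E}\Lambda_j^t(w)\mid\mathcal F_j]\le2Rp_j^a .$$
*Also, $\mathbb E\sum_{j\ge0}p_jd_j^t(w)\le R+1$.*

*Proof.* If $\Gamma_i^t(w)$ contains a level-$i$ pick, then $\lambda^t(w)=i$. So (1) and Lemma 3.3(3) give
$$p_{i+1}\,\mathbb E[d_{i+1}^t(w)\mid\mathcal F_i]\le R\,\Pr[\lambda^t(w)=i\mid\mathcal F_i].$$
Summing over $i\ge j$ proves the first claim. The last claim follows because $p_0d_0^t(w)\le1$.

For the second claim, write $\Lambda_j^t(w)=p_{j+1}d_{j+1}^t(w)+\Lambda_{j+1}^t(w)$. The first term contributes at most $p_{j+1}p_j^as_j=Rp_j^a$, by (1) and Lemma 3.3(2) with threshold zero. The event $\mathcal E$ is determined by $\mathcal F_{j+1}$, so the second term contributes at most $R\Pr[\mathcal E\mid\mathcal F_j]\le Rp_j^a$. ∎

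We next name the changes that occur in a batch $t$.

- A vertex *arrives* at level $j$ if it is in $V_j^t\setminus V_j^{t-1}$. It *departs* if it is in $V_j^{t-1}\setminus V_j^t$.
- It is *released* at level $j$ if $\lambda^{t-1}(v)=j<\lambda^t(v)$. It is *captured* at level $j$ if $\lambda^t(v)=j<\lambda^{t-1}(v)$.
- It is a *seed* at level $j$ if it is in $V_j^{t-1}$ and the batch updates an edge between it and a level-$j$ pick of time $t-1$.
- A pick is *evicted* if its ticket is cancelled.

Suppose $w$ is captured at level $j$ and is not a seed there. It keeps its tails ticket and gains no edge to an old pick. It must therefore be adjacent to a vertex that receives a heads ticket in this batch. We call $w$ a *victim* of one such ticket.

An eviction at level $j$ is *natural* if the pick is a seed at some level at most $j$, and *induced* otherwise. By Lemma 3.1, the pick in an induced eviction departs level $j$. It is therefore a victim at an earlier level.

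A vertex $y$ is *natural at level $j$* if one of the following holds for some $i\le j$.

- The vertex $y$ is a seed at level $i$.
- We have $y\in\Gamma_i^{t-1}(x)$, where $x$ is a level-$i$ pick of time $t-1$ that is a seed at some level at most $i$.

A new ticket, arrival or release of $y$ at level $j$ is *natural* if $y$ is natural at level $j$, and *induced* otherwise. Whether a vertex is natural depends only on the batch and the state at time $t-1$.

Unless stated otherwise, the totals below run over all batches.

### 5.1 Natural Changes: Charging to the Updates

A *trigger* in batch $t$ is a triple $(j,y,Z)$, where $Z$ is a set of one or two vertices. It *fires* if all vertices of $Z$ are level-$j$ picks at time $t-1$. For each updated edge, in each orientation $(u,v)$, and for each level $j$, we list the following triggers.

- **T1:** $(j,v,\{u\})$.
- **T2:** $(j,y,\{u,v\})$ for each $y\in\Gamma_j^{t-1}(v)$.
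- **T3:** $(j,y,\{v\})$ for each $y\in\Gamma_j^{t-1}(v)$, if $u$ is a pick of some level $i<j$ at time $t-1$.

The list for level $j$ is determined by $\mathcal F_j$. If $y$ is natural at level $i$, then some trigger $(j,y,Z)$ with $j\le i$ and $y\in V_j^{t-1}$ fires. Give a trigger the *weight*
$$p_j^{|Z|}\Big(h_j+\sum_{z\in Z\cup\{y\}}d_j^t(z)\Big).$$

**Lemma 5.2.** *The expected total weight of the triggers is $O(N)$.*

*Proof.* Fix an oriented update $(u,v)$. Its T1 triggers have expected weight at most $\sum_jp_jh_j+2(R+1)$, by Lemma 5.1.

The T2 triggers at level $0$ weigh at most $p_0^2\,n(s_0+3n)\le4$. At a level $j\ge1$ they weigh at most
$$p_j\sum_{y\in\Gamma_{j-1}^{t-1}(v)}\big(1+\Lambda_{j-1}^t(y)+\Lambda_{j-1}^t(u)+\Lambda_{j-1}^t(v)\big).$$
Conditioning on $\mathcal F_{j-1}$ bounds the expectation by $(3R+1)R\,p_{j-1}\,\mathbb E\,d_{j-1}^{t-1}(v)$. By Lemma 5.1, the sum over $j$ is $O(1)$.

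If $u$ is a level-$i$ pick at time $t-1$, the T3 triggers together weigh at most
$$h_i\Lambda_i^{t-1}(v)+\sum_{y\in\Gamma_i^{t-1}(v)}\big(\Lambda_i^t(y)+\Lambda_i^t(v)\big).$$
Multiply by the indicator of that event and condition on $\mathcal F_i$. Lemma 5.1 bounds the expectation by $2Rp_i\big(h_i+2\,\mathbb E\,d_i^{t-1}(v)\big)$. The sum over $i$ is again $O(1)$. ∎

Call a level-$i$ pick $x$ *heavy* at time $t$ if $d_i^t(x)>Ks_i$. Also put
$$q_i^t(y)=\sum_{z\in\Gamma_i^t(y)}\big(d_i^t(y)+d_i^t(z)\big).$$

**Lemma 5.3.** *Each of the following is $O(N)$.*

- *$A$, the expected sum of $h_j+d_j^t(y)$ over the triggers $(j,y,Z)$ that fire.*
- *$B$, the expected sum of $h_i+\sum_{l>i}d_l^{t-1}(w)$ over all levels $i$ and all victims $w$ of natural tickets at level $i$.*
- *$C=\sum_is_iC_i$. Here $C_i$ is the expected number of pairs $(y,t)$ such that $y$ is natural at level $i$ and $\Gamma_i^t(y)$ contains a heavy level-$i$ pick at time $t$.*
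- *$D$, the expected sum of $p_iq_i^t(y)$ over all levels $i$ and all natural arrivals $y$ at level $i$.*

*Proof.* Fix a trigger $(j,y,Z)$ and condition on $\mathcal F_j$. Let $\mathcal E$ be the event that it fires, and put $\pi=p_j^{|Z|}$. We show that its expected contribution to each total is at most a constant times its weight. Lemma 5.2 then completes the proof. For $A$, this follows from $\Pr[\mathcal E\mid\mathcal F_j]\le\pi$.

*The total $B$.* A victim of a ticket of $y$ at a level $i\ge j$ lies in $\Gamma_j^t(y)$. Given everything that happens before round $i$ of batch $t$, the vertex $y$ receives a heads ticket in that round with probability at most $p_i$. This history determines $\mathcal E$, the set $\Gamma_j^t(y)$, and all degrees at time $t-1$. So in the unconditional expectation we may replace the indicator of that ticket by $p_i$. The resulting expression is
$$\mathbf 1_{\mathcal E}\sum_{w\in\Gamma_j^t(y)}\sum_{i\ge j}p_i\Big(h_i+\sum_{l>i}d_l^{t-1}(w)\Big)\le\mathbf 1_{\mathcal E}\sum_{w\in\Gamma_j^t(y)}\big(O(1)+\Lambda_j^{t-1}(w)\big),$$
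where we used $\sum_{i<l}p_i\le p_l$. Given $\mathcal F_j$, its expectation is $O(\pi\,d_j^t(y))$ by Lemma 5.1.

*The total $C$.* Consider a possible heavy pick $x\in\Gamma_j^t(y)$, first at level $j$. If $x\notin Z$, it contributes at most $s_j\cdot\pi p_j=\pi$, by Lemma 3.3(1). If $x\in Z$, it contributes at most $s_j\pi\,\mathbf 1[d_j^t(x)>Ks_j]\le\pi\,d_j^t(x)$.

At a level $i>j$, condition on $\mathcal F_i$. The vertex $x$ is a pick with probability at most $p_i$. It therefore contributes at most $\mathbf 1_{\mathcal E}\mathbf 1[d_i^t(x)>Ks_i]\le\mathbf 1_{\mathcal E}\,p_id_i^t(x)$. These terms sum to $\mathbf 1_{\mathcal E}\Lambda_j^t(x)$, which has expectation at most $2R\pi$.

*The total $D$.* A natural arrival at level $i$ has a fired trigger at a level $j<i$, since $y\notin V_i^{t-1}$. Moreover,
$$\sum_{i>j}p_iq_i^t(y)\le\sum_{z\in\Gamma_j^t(y)}\big(\Lambda_j^t(y)+\Lambda_j^t(z)\big).$$
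By Lemma 5.1, the contribution is at most $4R\pi\,d_j^t(y)$. ∎

### 5.2 Induced Changes: Charging in Aggregate

We use the following expected totals for level $j$.

| Symbol | Expected total of |
|---|---|
| $\alpha_j$ | induced arrivals at level $j$ |
| $\tau_j$ | induced tickets at level $j$ issued to vertices that do not arrive at level $j$ |
| $\rho_j$ | induced releases at level $j$ |
| $\kappa_j$ | victims of induced tickets at level $j$ |
| $M_j$ | $\min(d_j^{t-1}(x),Ks_j)$ over all $x$ that are victims at a level before $j$ |
| $Q_j$ | $d_j^{t-1}(v)+d_j^t(v)+d_j^{t-1}(w)+d_j^t(w)$ over all edges $vw$ that enter or leave $H_j$ |

Put $W=\sum_jp_jQ_j$.

Call $(x,y)$ a *departure pair* of level $j$ if $x$ departs level $j$ and $y\in\Gamma_j^{t-1}(x)$. These pairs are determined by $\mathcal F_j$. The edge $xy$ leaves $H_j$, so
$$\mathbb E\sum_{\text{departure pairs }(x,y)}d_j^t(y)\le Q_j.\tag{2}$$

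We will repeatedly use the following observation.

> $(\ast)$ Suppose $y\in V_j^{t-1}\cap V_j^t$ is not natural at level $j$. Then $y$ keeps any level-$j$ ticket it had. It can lose a level-$j$ pick neighbor $x$ only through an induced eviction of $x$, and in that case $(x,y)$ is a departure pair.

A pick can dominate far more than $s_j$ vertices, so one eviction can cause many new tickets. The next lemma shows that the excess was paid for when those vertices became dominated.

**Lemma 5.4.** $\tau_j\le p_jM_j+\alpha_j+C_j$.

*Proof.* For the analysis, assign each ticketless vertex of level $j$ to a pick neighbor, its *owner*. The assignment lasts until the vertex departs, the owner is evicted, or their edge is deleted. If the vertex is then in the level and ticketless at the end of the batch, it receives a new assignment. Call an assignment *heavy* if the owner is heavy when it is made, and *light* otherwise.

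At time $t-1$, a pick $x$ has at most $\min(d_j^{t-1}(x),Ks_j)$ light assignments. To see the second bound, consider the most recent of them. When it was made, all these vertices were neighbors of $x$, and $x$ was not heavy.

The pick in an induced eviction is a victim at an earlier level. This is determined by $\mathcal F_j$, and given $\mathcal F_j$ the vertex is a pick with probability at most $p_j$. So induced evictions end at most $p_jM_j$ light assignments in expectation.

Let $o$ be the expected number of assignments ended by induced evictions. Let $b$ be the expected number of these in which the vertex is not natural at level $j$ and receives a new assignment in the same batch. By $(\ast)$, every ticket counted in $\tau_j$ goes to a vertex that has just lost its owner through an induced eviction. Hence $\tau_j+b\le o$.

Also by $(\ast)$, every new assignment goes to a natural vertex, to an induced arrival, or to a vertex counted in $b$. The expected number of heavy assignments ever made is thus at most $C_j+\alpha_j+b$. It follows that
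$$\tau_j+b\le o\le p_jM_j+C_j+\alpha_j+b.\qquad∎$$

**Lemma 5.5.** *The following inequalities hold.*

1. $\alpha_j\le\sum_{i<j}\rho_i$.
2. $\sum_jM_j\le B+K\sum_js_j\sum_{i<j}\kappa_i$.
3. $\rho_j\le\tau_j+p_jM_j$.
4. $\kappa_j\le K\tau_j+(K+1)\alpha_j+e^{-K}p_j^2Q_j$.

*Proof.* (1) A vertex that arrives at level $j$ is released at an earlier level. If the arrival is induced, so is the release.

(2) Victims of natural tickets contribute at most $B$ in total. Each victim of an induced ticket contributes at most $Ks_j$ to $M_j$.

(3) Consider an induced release of $y$ at level $j$. If $y$ had no ticket, it receives one, and it is counted in $\tau_j$. Otherwise, by $(\ast)$, it held a tails ticket and was adjacent to a pick $x$ whose eviction is induced. Picks are independent, so $y$ is counted in $Y^{t-1}(\Gamma_j^{t-1}(x))$. By Lemma 3.3(1) and (2),
$$\mathbb E\big[\mathbf 1[x\text{ is a pick at time }t-1]\;Y^{t-1}(\Gamma_j^{t-1}(x))\bigm|\mathcal F_j\big]\le p_j\min(d_j^{t-1}(x),s_j).$$
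Summing over the victims $x$ of earlier levels gives at most $p_jM_j$.

(4) The victims of a heads ticket issued to $y$ hold tails tickets at time $t$, and $y$ has no pick neighbor. Their number is therefore at most
$$Y^t(\Gamma_j^t(y))\le Ks_j+\big(Y^t(\Gamma_j^t(y))-Ks_j\big)^+.$$
Whether a ticket is induced is known before its coin is flipped. The expected number of induced heads tickets is thus at most $p_j(\tau_j+\alpha_j)$. The terms $Ks_j$ contribute at most $K(\tau_j+\alpha_j)$.

It remains to bound the excess terms. Induced arrivals at level $j$ are determined by $\mathcal F_j$. For each one, Lemma 3.3(2) with $a=1$ bounds the expected excess by $e^{-K}\le1$.

Every other holder $y$ of an induced ticket belongs to a departure pair $(x,y)$ in which $x$ is a pick at time $t-1$. Its excess counts only if $y$ is a pick at time $t$, and is zero unless $d_j^t(y)>Ks_j$. Lemma 3.3(2) with $a=2$ bounds the expected excess for the pair by
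$$p_j^2s_je^{-K}\,\mathbf 1[d_j^t(y)>Ks_j]\le e^{-K}p_j^2\,d_j^t(y).$$
Now apply (2). ∎

We now price each induced change at level $j$ by $s_j$. Define
$$\bar\rho=\sum_js_j\rho_j,\qquad\bar\kappa=\sum_js_j\kappa_j,\qquad\bar\tau=\sum_js_j\tau_j,\qquad M=\sum_jM_j.$$
Prices fall by a factor of $R$ from one level to the next, which outweighs the factors of $K$ above.

**Lemma 5.6.** $\bar\rho\le8B+6C+4e^{-K}W$, *and* $\bar\kappa=O(B+C+W)$.

*Proof.* Let $\theta=1/(R-1)$, so that $\sum_{j>i}s_j\le\theta s_i$. Lemmas 5.4 and 5.5 give
$$\bar\tau\le M+\theta\bar\rho+C,\qquad\bar\rho\le\bar\tau+M,$$
$$\bar\kappa\le K\bar\tau+(K+1)\theta\bar\rho+e^{-K}W,\qquad M\le B+K\theta\bar\kappa.$$
The first two imply $\bar\rho\le4M+2C$ and $\bar\tau\le3M+2C$. Since $K=25$ and $(K+1)\theta\le1$, the third gives
$$\bar\kappa\le79M+52C+e^{-K}W.$$
Since $K\theta<1/399$, the fourth then gives $M\le2B+C+e^{-K}W$. Substituting this bound proves both claims. ∎

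### 5.3 Overall Cost Bounds

**Lemma 5.7.** $W=O(N)$. *Consequently $\bar\rho$ and $\bar\kappa$ are $O(N)$.*

*Proof.* We first reduce to edges that enter a level. Suppose that in one batch a vertex loses $a$ edges of $H_j$ and gains $b$, so that its degree changes from $d$ to $d'=d-a+b$. It contributes $(a+b)(d+d')$ to $Q_j$. We have
$$(a+b)(d+d')+3(d'^2-d^2)=(4b-2a)(d+d')\le12\,bd'.$$
The inequality is clear if $a\ge2b$. Otherwise $d\le d'+b\le2d'$, and it follows again.

The squares telescope, starting from degree zero. Hence $W\le12W^+$, where $W^+$ is the expected sum of $p_j(d_j^t(v)+d_j^t(w))$ over all levels $j$ and all edges $vw$ entering $H_j$.

An entering edge either is inserted by the batch or has an arriving endpoint. Inserted edges contribute at most $2(R+1)N$, by Lemma 5.1. Natural arrivals contribute at most $D$. Each remaining arrival follows an induced release.

Consider an induced release of $y$ at level $i$, an event determined by $\mathcal F_{i+1}$. Omit the superscript $t$, and write $\xi(v)=(d_{i+1}(v)-Ks_i)^+$. By Lemma 5.1, the expected contribution of all resulting arrivals, given $\mathcal F_{i+1}$, is at most
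$$\sum_{z\in\Gamma_{i+1}(y)}\Big(p_{i+1}\big(d_{i+1}(y)+d_{i+1}(z)\big)+2R\Big).$$
Using $d_{i+1}(v)\le Ks_i+\xi(v)$ and $p_{i+1}s_i=R$, this is at most
$$4RK\big(Ks_i+\xi(y)\big)+Rp_i\sum_{z\in\Gamma_i(y)}\big(\xi(y)+\xi(z)\big).$$
If $\xi(y)>0$, then $K\le p_id_i(y)$. The last expression is therefore at most
$$4RK^2s_i+Rp_i\sum_{z\in\Gamma_i(y)}\big(5\xi(y)+\xi(z)\big).\tag{3}$$

The first term of (3) sums to $4RK^2\bar\rho$. For the second, $(\ast)$ supplies a departure pair $(x,y)$ in which $x$ is a level-$i$ pick at time $t-1$. For every $v$, inequality (1) and Lemma 3.3(2) give
$$\mathbb E\big[\mathbf 1[x\text{ is a level-}i\text{ pick at time }t-1]\;\xi(v)\bigm|\mathcal F_i\big]\le e^{-K}.$$
Each pair thus contributes at most $6Re^{-K}p_id_i(y)$. By (2), all pairs at all levels contribute at most $6Re^{-K}W$.

Combining these bounds with Lemmas 5.3 and 5.6,
$$W\le O(N)+48RK^2\bar\rho+72Re^{-K}W\le O(N)+(192RK^2+72R)\,e^{-K}W.$$
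For $R=10^4$ and $K=25$, the coefficient of $W$ on the right is less than $1/50$. Since $W$ is finite, $W=O(N)$. The last claim follows from Lemma 5.6. ∎

**Lemma 5.8.** *The expected work of Figure 1 over all batches is $O(N)$.*

*Proof.* Applying the updates costs $O(N)$. If a batch starts its loop at round $j$, then a T1 trigger of level $j$ has fired. It pays for the $h_j$ iterations, so the loop overhead is $O(A)$.

Call it an *action* on a vertex to clear its flag, to move it, or to scan its edges because it is a candidate whose coin is heads. There are $O(1)$ actions per vertex per batch. A vertex is opened at most once. Once it moves to a finite level, or is a candidate whose coin is heads, its final level is fixed. It follows that each edge is touched $O(1)$ times per batch.

Each queue entry is charged to an update or an edge touch. An open vertex costs $O(1)$ per round. By Lemma 2.1, computing $P$ takes expected work linear in the vertices and edges scanned. The same holds for the other batch operations.

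It remains to pay for the actions. Suppose the first action on $y$ occurs in round $j$. This action and all later ones touch only edges of $H_j^t$ incident on $y$. Finding those edges takes $O(h_j)$ dictionary lookups. There are three cases.

1. *The vertex $y$ is natural at level $j$.* Its cost is $O(h_j+d_j^t(y))$, which is covered by a fired trigger at a level at most $j$. The total is $O(A)$.

2. *It is not natural, and it is opened or scanned as a candidate.* By $(\ast)$, we have $\lambda^{t-1}(y)=j$, and $y$ belongs to a departure pair $(x,y)$ in which $x$ was a pick. Given $\mathcal F_j$, the vertex $x$ is a pick with probability at most $p_j$. By (2), the terms $d_j^t(y)$ total at most $W$ in expectation. The term $h_j$ is needed only if $y$ is opened, which is an induced release. Those terms total at most $\bar\rho$.

3. *It is not natural, and it is captured.* Then $y$ is a victim, and its move touches only edges with label greater than $j$. Such an edge was inserted in this batch, has an open endpoint, or belongs to $H_{j+1}^{t-1}$. Edges of the first two kinds have already been paid for. The remaining cost is $O(h_j+d_{j+1}^{t-1}(y))$.

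In the third case, victims of natural tickets cost $O(B)$ in total. For a victim of an induced ticket, put $d=d_{j+1}^{t-1}(y)$. Then $h_j+d\le2s_j+p_{j+1}d^2$. All $d$ of these edges leave $H_{j+1}$, so they contribute at least $d^2$ to $Q_{j+1}$. Such victims therefore cost $O(\bar\kappa+W)$ in total.

The expected work is $O(N+A+B+\bar\rho+\bar\kappa+W)$. This is $O(N)$ by Lemmas 5.3 and 5.7. ∎

**Lemma 5.9.** *Each batch has depth $O(\log^3 n)$ whp.*

*Proof.* There are at most $L+1=O(\log n)$ rounds. Each uses a constant number of standard batch operations and one static greedy MIS computation. The order restricted to the candidates with heads is uniformly random. So Lemma 2.1 bounds the depth of a round by $O(\log^2 n)$ whp. ∎

Theorem 1.1 follows from Lemmas 4.1, 5.8 and 5.9 and the cost of initialization. The vertices that join or leave the MIS are among those whose flags are changed, so they can be reported within the same bounds.

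## 6 Conclusion

MIS can be maintained in the parallel batch-dynamic setting with constant expected amortized work per update, as maximal matching and $(\Delta+1)$-coloring can. The main step is to let each random choice be cancelled only by older ones. This keeps the choices hidden when the algorithm repairs its solution lazily, and it reduces each repair to a static parallel computation.

Several questions remain. Lemmas 5.4 and 5.7 use amortization, and we do not obtain a constant bound per update for each individual batch. The levels are processed one after another, which costs a logarithmic factor in depth. Finally, the argument does not extend directly to independent sets in hypergraphs. Blocking a vertex there can require two picks, and the coin of one can affect the lifetime of the other.
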